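\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\re}{\operatorname{Re}}

\title{Tur\'an's irreducibility problem for most leading coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an integer polynomial of degree $n$ with leading coefficient $a$. Tur\'an asked whether $f$ can be made irreducible, without raising its degree, by changing its coefficients by an absolutely bounded total amount. We prove that it can whenever $a$ has a prime power divisor of size at least $|a|^{n^{-1/4}}$, whatever the other coefficients are. Hence the answer is affirmative, uniformly in the degree and the height, for all leading coefficients outside a set of arbitrarily small density. We also treat arbitrary leading coefficients when few critical values of $f$ are small. The problem in full generality is not settled here.
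\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Statement of the main results}

Eisenstein's criterion shows that no integer polynomial is very far from an irreducible one. To quantify this, let $L(f)$ be the sum of the absolute values of the coefficients of $f\in\Z[x]$. For $f$ of degree $n\geq1$, define
\[
\dd(f)=\min\{L(f-g)\colon g\in\Z[x],~\deg g=n,~\text{$g$ is irreducible over $\Q$}\}.
\]
The criterion at the prime $2$ gives
\begin{equation}
\label{eqn:eisenstein}
\dd(f)\leq n+2.
\end{equation}
In the 1960s, Tur\'an asked whether every $f$ lies within an absolutely bounded distance of an irreducible polynomial of degree at most $n$ (see \cite{Schinzel67} and the survey \cite{Filaseta}). In this paper, we prove that\footnote{The notations $A\ll B$, $B\gg A$, and $A=O(B)$ all mean that $|A|\leq cB$ for a constant $c$, which is absolute unless a subscript indicates otherwise. We put $\log^+y=\log\max\{1,y\}$.} $\dd(f)\ll1$ under a mild condition on the leading coefficient alone.

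Computations begun by B\'erczes and Hajdu \cite{BH} and extended by Filaseta and Mossinghoff \cite{FM} show that $\dd(f)\leq5$ for $n\leq40$. For general $n$, earlier work relaxes one of Tur\'an's two requirements. Schinzel \cite{Schinzel70} relaxed the condition on the degree. Writing $\|f\|$ for the Euclidean norm of the coefficients, he found an irreducible $g$ with $L(f-g)\leq3$ and $\deg g\leq\exp((5n+7)(\|f\|^2+3))$. Banerjee and Filaseta \cite{BF} improved this to
\begin{equation}
\label{eqn:BF}
\deg g\ll n\,5^{8\|f\|^2}.
\end{equation}
Gy\H{o}ry \cite{Gyory} kept the degree and relaxed the condition on the distance. He proved that $f+b$ is irreducible for an integer $b$ which is bounded in terms of $n$ and the number of prime factors of the leading coefficient.

For a nonzero integer $a$, let $P(a)$ be the largest prime power dividing $a$, with $P(\pm1)=1$.

\begin{thm}
\label{thm:main}
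There exists an absolute constant $C$ with the following property. If $f\in\Z[x]$ has degree $n\geq1$ and leading coefficient $a$, and
\begin{equation}
\label{eqn:hyp}
\log P(a)\geq n^{-1/4}\log|a|,
\end{equation}
then $\dd(f)\leq C$.
\end{thm}

\begin{remark}
The hypothesis \eqref{eqn:hyp} restricts neither the height of $f$ nor the number of prime factors of $a$. The upper density of the integers $a$ which fail it tends to zero faster than any power of $n$.
\end{remark}

The condition on $a$ can be traded for an archimedean condition on $f$.

\begin{thm}
\label{thm:critical}
There exists an absolute constant $C$ with the following property. Let $f\in\Z[x]$ have degree $n\geq1$. If at most $n/3$ of the roots $\xi$ of $f'$, counted with multiplicity, satisfy
\[
|f(\xi)|<L(f)^{n^{-1/4}},
\]
then $\dd(f)\leq C$.
\end{thm}

\begin{remark}
These theorems fall short of a full solution of Tur\'an's problem. We describe what is left in Section \ref{subsec:remaining}.
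\end{remark}

In both proofs, we consider the polynomials $f+u$, where $u$ has bounded length and degree at most $n^{1/30}$. When $\log L(f)\leq n^5$, we follow the strategy that Breuillard and Varj\'u \cite{BV} introduced for random polynomials: the number of irreducible factors of $f+u$ is read off from its average number of roots modulo primes. Our perturbations have boundedly many terms, so we need an exponential sum estimate of Bourgain \cite{Bourgain} to distribute their values. In place of the Riemann hypothesis assumed in \cite{BV}, we use the zero-free half-plane for Dedekind zeta functions proved in the recent preprints \cite{CT,Liu}, which extend \cite{OpenAI}. This is our only use of those preprints.

When $L(f)$ is very large, the primes which detect the factorization are too large for so few perturbations to equidistribute, and a different argument is needed. Suppose that many of the polynomials $f+u$ are reducible, and choose a factor of each. Their roots lie in an adelic set whose capacity is not much larger than $1$. By the product formula, the factors then give vectors whose pairwise inner products, for a natural energy pairing, have a small upper bound. This resembles Mumford's gap principle \cite{Mumford}.

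Every prime dividing $a$ contributes to the pairing, so the vectors lie in a space whose dimension cannot be bounded in terms of $n$. We cannot count them by a packing argument in that space. Instead, we use positivity to discard all but one place. If $a$ accounts for much of the height of $f$, we keep the prime dividing $P(a)$. Otherwise we keep the archimedean place, where the Schur product theorem reduces matters to vectors of dimension at most $n$.

\section{Arithmetic applications}

In this section, $C\geq3$ is a constant for which Theorems \ref{thm:main} and \ref{thm:critical} both hold. Define
\[
U(a)=\frac{\log|a|}{\log P(a)}\quad(|a|\geq2),\qquad U(\pm1)=1.
\]

\subsection{Most leading coefficients}

The number $\omega(a)$ of distinct prime factors of $a$, which appears in Gy\H{o}ry's theorem, is bounded only on sets of density zero. The quantity $U(a)$ is at most $\omega(a)$ when $|a|\geq2$, and it is bounded on sets of density arbitrarily close to $1$. Let $\varrho$ denote the Dickman function, which satisfies $\varrho(y)\leq1/\Gamma(y+1)$.

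\begin{cor}
\label{cor:density}
Every nonconstant $f\in\Z[x]$ with leading coefficient $a$ satisfies
\[
\dd(f)\leq\max\{C,U(a)^4+2\}.
\]
For $t\geq C$, the set of integers which occur as the leading coefficient of some $f$, of any degree, with $\dd(f)>t$ has upper density at most $\varrho((t-2)^{1/4})$.
\end{cor}

\begin{proof}
If $\dd(f)>C$, then Theorem \ref{thm:main} and \eqref{eqn:eisenstein} give $U(a)^4>n\geq\dd(f)-2$. This is the first claim. If also $\dd(f)>t$ and $|a|\leq X$, then each prime factor of $a$ is at most $X^{(t-2)^{-1/4}}$. The second claim now follows from Dickman's theorem.
\end{proof}

\begin{remark}
One may also apply Theorem \ref{thm:main} to $f+x^{n+1}$. Thus the right side of \eqref{eqn:BF} can be replaced by $n+1$ for every $f$, provided that the distance $3$ is replaced by $C+1$.
\end{remark}

\subsection{The remaining polynomials}
\label{subsec:remaining}

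A polynomial far from every irreducible one must have both of its extreme coefficients inside long runs of smooth integers.

\begin{cor}
\label{cor:runs}
Let $t\geq0$, and let $f$ have degree $n$ and leading coefficient $a$. If $\dd(f)>C+t$, then $U(b)>n^{1/4}$ for every nonzero integer $b$ such that $|b-a|\leq t$ or $|b-f(0)|\leq t$.
\end{cor}

\begin{proof}
Necessarily $n\geq2$. Replace the relevant coefficient of $f$ by $b$, obtaining $f_1$ with $\dd(f_1)>C$. In the first case, apply Theorem \ref{thm:main} to $f_1$. In the second, apply it to $x^nf_1(1/x)$, noting that reversal permutes the irreducible polynomials of degree $n$.
\end{proof}

Arbitrarily long runs of smooth integers exist \cite{BW}, and we do not see how to derive a contradiction from Corollary \ref{cor:runs}. A typical polynomial left untreated has such extreme coefficients, has enormous height, and has all of its roots within about $|a|^{-1/n}$ of one real number.

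\section{Properties of sparse perturbations}

From now on, $n$ exceeds a sufficiently large absolute constant. This is permitted by \eqref{eqn:eisenstein}.

\subsection{Mahler measure}

If $A\in\Z[x]$ has degree $m$, leading coefficient $c$, and roots $\alpha_1,\ldots,\alpha_m$, then its Mahler measure is $M(A)=|c|\prod_i\max\{1,|\alpha_i|\}$. If $A$ divides a nonzero polynomial $g$ in $\Z[x]$, then we have the classical bounds
\begin{equation}
\label{eqn:mahler}
M(A)\leq M(g)\leq L(g),\qquad |\Disc A|\leq m^mM(A)^{2m-2}.
\end{equation}
If $A$ is irreducible, then the discriminant of the field $\Q[x]/(A)$ divides $\Disc A$.

\subsection{A random perturbation}

We need two known results. The first is the case $r=1$ of \cite[Theorem 2]{Bourgain}, and the second is \cite[Theorem 1.1]{ESS}.

\begin{lem}[Bourgain]
\label{lem:bourgain}
For each $\epsilon>0$, there exists $\delta>0$ with the following property. If $p$ is a sufficiently large prime, $\lambda\in\F_p^{\times}$ has order greater than $p^{\epsilon}$, and $J>p^{\epsilon}$ is an integer, then
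\[
\max_{\xi\in\F_p^{\times}}\Big|\sum_{j=1}^{J}e^{2\pi i\xi\lambda^j/p}\Big|\leq Jp^{-\delta}.
\]
\end{lem}

\begin{lem}[Evertse--Schlickewei--Schmidt]
\label{lem:ESS}
Let $c_1,\ldots,c_s\in\CC^{\times}$, and let $\Gamma$ be a subgroup of $(\CC^{\times})^s$ of finite rank $r$. The equation $c_1y_1+\cdots+c_sy_s=1$ has at most $\exp((6s)^{3s}(r+1))$ solutions in $\Gamma$ for which no nonempty subsum of the left side vanishes.
\end{lem}

Let $\delta$ be given by Lemma \ref{lem:bourgain} with $\epsilon=10^{-4}$, and fix an integer $k\geq\max\{2200,2/\delta\}$. Let $B$ be a positive integer, to be fixed in Lemma \ref{lem:admissible}. Both $k$ and $B$ are absolute constants. Put
\[
D=\lfloor n^{1/30}\rfloor,\qquad L_0=B+k,\qquad \cU=\{u\in\Z[x]\colon\deg u\leq D,~L(u)\leq L_0\}.
\]
Note that $0,1\in\cU$. Our random element of $\cU$ is
\begin{equation}
\label{eqn:random}
u(x)=b+x^{j_1}+\cdots+x^{j_k},
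\end{equation}
where $b\in\{1,\ldots,B\}$ and $j_1,\ldots,j_k\in\{1,\ldots,D\}$ are independent and uniformly distributed.

\begin{lem}
\label{lem:anti}
If $\alpha\in\CC^{\times}$ has multiplicative order $t\leq\infty$ and $c\in\CC$, then
\[
\PP(\alpha^{j_1}+\cdots+\alpha^{j_k}=c)\ll_k\min\{t,D\}^{-k/2}.
\]
\end{lem}

\begin{proof}
Put $y=\min\{t,D\}$. Each $\alpha^{j_i}$ takes any given value with probability at most $2/y$. Given a solution, repeatedly remove a minimal nonempty vanishing subsum. This partitions the indices into sets $I_0,I_1,\ldots,I_r$. For $l\geq1$, the set $I_l$ supports a minimal vanishing sum, so $|I_l|\geq2$. The set $I_0$ is either empty or supports a sum equal to $c$ with no vanishing subsum.

Fix one of the $O_k(1)$ partitions, and apply Lemma \ref{lem:ESS} to powers of the group generated by $\alpha$. There are $O_k(1)$ possibilities for the terms indexed by $I_0$, so the condition on $I_0$ has probability $O_k(y^{-|I_0|})$. For $l\geq1$, one term indexed by $I_l$ determines the others up to $O_k(1)$ possibilities. The condition on $I_l$ therefore has probability $O_k(y^{1-|I_l|})=O_k(y^{-|I_l|/2})$. These conditions are independent, and the lemma follows.
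\end{proof}

We call a polynomial of degree $n$ \emph{admissible} if it has more than $n/2$ distinct roots, none of which is zero or a root of unity.

\begin{lem}
\label{lem:admissible}
One can choose $B$ so that the following hold for every $F\in\Z[x]$ of degree $n$.
\begin{enumerate}
\item For $u$ as in \eqref{eqn:random}, the polynomial $F+u$ is admissible with probability at least $9/10$.
\item There exist $n^{17}$ polynomials of the form $F+u$ with $u\in\cU$, no two of which have a common root.
\end{enumerate}
\end{lem}

\begin{proof}
If $F+u$ vanishes at a root of unity of order $t$, then it vanishes at $e^{2\pi i/t}$, and $t\leq2n^2$. By Lemma \ref{lem:anti}, the probability that this occurs for some $t>t_0$ is $O_k(t_0^{-1}+n^2D^{-k/2})$, uniformly in $B$. We fix $t_0$ so that this is at most $1/20$ for large $n$, and we take $B=20(t_0+2)$.

Now fix $j_1,\ldots,j_k$. At most $t_0+1$ values of $b$ make $F+u$ vanish at zero or at a root of unity of order at most $t_0$. At most one value of $b$ leaves $F+u$ with at most $n/2$ distinct roots. Indeed, two such values would together give at least $n$ roots of the common derivative, which has degree $n-1$. Since $(t_0+2)/B=1/20$, Part 1 follows.

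For Part 2, take $2n^{17}$ independent copies of $u$. By Part 1 and Markov's inequality, at least $n^{17}$ of the polynomials $F+u$ are admissible with probability at least $4/5$. By Lemma \ref{lem:anti}, the probability that two admissible ones share a root is $O(n^{35}D^{-k/2})$. This tends to zero because $k\geq2200$.
\end{proof}

\section{Detecting irreducibility modulo primes}

Polynomials of moderate height require no further hypothesis.

\begin{prop}
\label{prop:small}
If $f\in\Z[x]$ has degree $n$ and $\log L(f)\leq n^5$, then $f+u$ is irreducible over $\Q$ for some $u\in\cU$.
\end{prop}

\subsection{Preliminary estimates}

The following result is \cite[Theorem 1.1]{CT}. The main theorem of \cite{Liu} gives a wider region.

\begin{thm}[Cureton--Thorner]
\label{thm:quasi}
For every number field $K$, the Dedekind zeta function $\zeta_K(s)$ has no zero with $\re(s)>31/32$.
\end{thm}

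Fix a smooth function $w\geq0$ supported in $[1,2]$ with $\int w(y)\,dy=1$.

\begin{lem}
\label{lem:PIT}
If $K$ has degree at most $n$ and discriminant $D_K$, and $X\geq2$, then
\[
\sum_{\mathfrak{a}}\Lambda_K(\mathfrak{a})\,w\Big(\frac{\mathrm{N}\mathfrak{a}}{X}\Big)=X+O\big(X^{31/32}(n+\log|D_K|)\big).
\]
\end{lem}

\begin{proof}
Let $\widetilde w$ be the Mellin transform of $w$, which is entire and decays rapidly in vertical strips. We apply Mellin inversion and move the contour to $\re(s)=-1/2$. The sum equals
\[
X-\sum_{\rho}\widetilde w(\rho)X^{\rho}+O(n+\log|D_K|),
\]
where $\rho$ runs over the nontrivial zeros of $\zeta_K(s)$. The number of these with imaginary part in $[T,T+1]$ is $O(\log|D_K|+n\log(|T|+2))$; see \cite[Chapter 5]{IK}. The lemma now follows from Theorem \ref{thm:quasi}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}

Let $X=n^{300}$, and let $g=f+u$ with $u$ as in \eqref{eqn:random}. Let $N_g(p)$ be the number of $\lambda\in\F_p^{\times}$ of order greater than $D$ such that $g(\lambda)=0$. We estimate
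\[
S(g)=\sum_pN_g(p)\,w(p/X)\log p
\]
in two ways.

First, let $p\in[X,2X]$, so that $D>p^{1/10^4}$. If $\lambda$ has order greater than $D$, then Lemma \ref{lem:bourgain} and the orthogonality of additive characters give
\[
\PP(g(\lambda)=0)\leq p^{-1}+p^{-k\delta}\leq p^{-1}+p^{-2}.
\]
We sum over $\lambda$ and use the prime number theorem to obtain
\begin{equation}
\label{eqn:upper}
\mathbb{E}\,S(g)\leq(1+o(1))X.
\end{equation}

Second, suppose that $g$ is admissible. Let $A_1,\ldots,A_r$ be its distinct nonconstant irreducible factors in $\Z[x]$, up to sign, and let $K_i=\Q[x]/(A_i)$. By \eqref{eqn:mahler}, we have $\log|D_{K_i}|\ll n^6$. With $a$ the leading coefficient of $g$, the integer
\[
a\cdot g(0)\cdot\Disc(A_1\cdots A_r)\prod_{t\leq D}\Res(g,x^t-1)
\]
is nonzero, and its absolute value is $\exp(O(n^6))$. Let $p$ be a prime not dividing it. Then every root of $g$ in $\F_p$ is nonzero, has order greater than $D$, and is a root of exactly one $A_i$. By the Dedekind--Kummer theorem, $N_g(p)$ is the total number of prime ideals of norm $p$ in the fields $K_1,\ldots,K_r$.

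We now sum Lemma \ref{lem:PIT} over these fields. The excluded primes contribute $O(n^7\log X)$, and the ideals whose norm is not prime contribute $O(n\sqrt X)$. Therefore,
\[
S(g)=rX+O(rn^6X^{31/32}+n\sqrt X+n^7\log X)=rX(1+O(1/n)).
\]
If every admissible $g$ had $r\geq2$, then Lemma \ref{lem:admissible} would give $\mathbb{E}\,S(g)\geq(9/5-o(1))X$, contrary to \eqref{eqn:upper}. Hence some admissible $g$ has $r=1$. Since it has more than $n/2$ distinct roots, it is irreducible over $\Q$. \qed

\section{An inequality for factors of neighbouring polynomials}

Throughout this section, $F\in\Z[x]$ has degree $n$ and leading coefficient $a$, and $h$ is a real number such that
\begin{equation}
\label{eqn:h}
h\geq n^5,\qquad\log L(F)\leq h+1.
\end{equation}
By a \emph{neighbouring factor}, we mean a nonconstant irreducible $A\in\Z[x]$ which divides $F+u$ for some $u\in\cU$. We identify $A$ with $-A$. The leading coefficient of $A$ divides $a$, and $\log M(A)\leq2h$ by \eqref{eqn:mahler}.

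Let $\Delta>0$. We call a simple root $\gamma\in\CC$ of $F$ \emph{$\Delta$-isolated} if there exists $r\geq1/|F'(\gamma)|$ with the following property. For every $u\in\cU$, the polynomial $F+u$ has exactly one root in the disc $|z-\gamma|<e^{\Delta}r$, counted with multiplicity, and that root satisfies $|z-\gamma|\leq r$.

\begin{prop}
\label{prop:large}
Let $\mathcal{A}$ be a set of at least $n^{17}$ neighbouring factors.
\begin{enumerate}
\item If $p^e$ exactly divides $a$, and the prime $p$ does not divide the leading coefficient of any $A\in\mathcal{A}$, then $\log p^e\ll hn^{-4/15}$.
\item Suppose that every $A\in\mathcal{A}$ has degree at most $n/2$. If $\Delta\geq n^2$ and $F$ has $s$ roots which are $\Delta$-isolated, then $s\Delta\ll hn^{11/15}$.
\end{enumerate}
\end{prop}

Part 1 is a quantitative instance of Fekete's finiteness theorem for sets of capacity less than $1$, in the adelic form due to Cantor \cite{Cantor}. Part 2 needs the finer information carried by the individual inner products.

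\subsection{Preliminary estimates}

We first dispose of the factors which have small degree and a large root.

\begin{lem}
\label{lem:liouville}
At most $n$ neighbouring factors of degree at most $n^{3/10}$ have a root $\alpha\in\CC$ with $\log|\alpha|\geq hn^{-3/10}$.
\end{lem}

\begin{proof}
Let $\alpha$ be such a root, and let $y$ be its distance from the nearest root of $F$. Let $r$ be the number of roots of $F$ of modulus at least $|\alpha|/2$. Since $\log M(F)\leq2h$, we have $r\leq3n^{3/10}$. For some $u\in\cU$,
\[
y^r(|\alpha|/2)^{n-r}\leq|F(\alpha)|=|u(\alpha)|\leq L_0|\alpha|^D.
\]
Hence $y^r\leq|\alpha|^{-n/2}$. This forces $r\geq1$ and $y\leq\exp(-hn^{2/5}/6)$.

If there were more than $n$ such factors, then two of them, say $A$ and $A'$, would have roots $\alpha$ and $\alpha'$ this close to the same root of $F$. Let $m$ and $m'$ be their degrees. Estimating the other differences of roots trivially, we would have
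\[
1\leq|\Res(A,A')|\leq|\alpha-\alpha'|\,2^{mm'}M(A)^{m'}M(A')^{m}\leq2\exp\Big(-\frac{hn^{2/5}}{6}+n+4hn^{3/10}\Big),
\]
which is false for large $n$.
\end{proof}

The next lemma says that if many vectors have small inner products, then so do their projections to any subspace, in mean square. The ambient dimension plays no role, and only an upper bound for the inner products is assumed. The weights in the proof are of the kind used for spherical codes by Delsarte, Goethals, and Seidel \cite{DGS}.

\begin{lem}
\label{lem:schur}
Let $Q$ and $\Gamma$ be real symmetric $R\times R$ matrices such that $\Gamma$ and $Q-\Gamma$ are positive semidefinite. Let $E,H\geq0$, and suppose that $Q_{ij}\leq E$ for $i\neq j$ and $Q_{ii}\leq H$ for all $i$. Then
\[
\tau:=\Big(\frac1{R^2}\sum_{i,j}\Gamma_{ij}^2\Big)^{1/2}\leq4E+2HR^{-1/3}.
\]
\end{lem}

\begin{proof}
Put $W_{ij}=(\tau+\Gamma_{ij})^2\geq0$. The matrices $(\tau^2)$ and $(\Gamma_{ij}^2)$ are positive semidefinite, the latter by the Schur product theorem. The trace of a product of two positive semidefinite matrices is nonnegative, so
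\[
\sum_{i,j}W_{ij}Q_{ij}\geq2\tau\sum_{i,j}\Gamma_{ij}Q_{ij}\geq2\tau\sum_{i,j}\Gamma_{ij}^2=2\tau^3R^2.
\]
On the other hand, $\sum_{i,j}W_{ij}\leq4\tau^2R^2$. Since $|\Gamma_{ij}|\leq H$, we also have $W_{ii}\leq4H^2$. Thus
\[
2\tau^3R^2\leq4E\tau^2R^2+4H^3R.
\]
If $\tau\geq4E$, then it follows that $\tau^3\leq4H^3/R$.
\end{proof}

\subsection{The local pairing}

We use a finite version of the energy pairing of Favre and Rivera-Letelier \cite{FRL}. Let $d$ be an ultrametric on a finite set $Y$. Let $c>0$, and let $\gamma_1,\ldots,\gamma_N\in Y$, with repetitions allowed. Put
\[
\Phi(y)=c\prod_{t=1}^Nd(y,\gamma_t).
\]
Let $\rho_t$ be the unique positive solution of
\begin{equation}
\label{eqn:radii}
c\prod_{t'=1}^N\max\{d(\gamma_t,\gamma_{t'}),\rho_t\}=1,
\end{equation}
and let $\rho=\min_t\rho_t$. If $V\geq1$ is an upper bound for $c$ and for all $d(\gamma_t,\gamma_{t'})$, then \eqref{eqn:radii} implies that
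\begin{equation}
\label{eqn:rho_lower}
\rho\geq V^{-N}.
\end{equation}

Let $Z_1,\ldots,Z_R$ be subsets of $Y$, each of size $m$. For each $r>0$, the closed balls of radius $r$ partition $Y$. For a ball $\mathcal{B}$ in this partition, we set
\[
\sigma_i(\mathcal{B},r)=\#(Z_i\cap\mathcal{B})-\frac mN\,\#\{t\colon\gamma_t\in\mathcal{B},~\rho_t\leq r\}.
\]
The \emph{local pairing} is the $R\times R$ matrix
\begin{equation}
\label{eqn:pairing}
Q(i,j)=\int_{\rho}^{\infty}\sum_{\mathcal{B}}\sigma_i(\mathcal{B},r)\sigma_j(\mathcal{B},r)\frac{dr}r.
\end{equation}
The integrand vanishes for large $r$, and the matrix is visibly positive semidefinite.

\begin{lem}
\label{lem:local}
For all $i$ and $j$, we have
\[
Q(i,j)\leq-\sum_{\substack{\alpha\in Z_i\\ \beta\in Z_j}}\log\max\{d(\alpha,\beta),\rho\}-\frac{m^2}N\log c+\frac mN\Big(\sum_{\alpha\in Z_i}\log^+\Phi(\alpha)+\sum_{\beta\in Z_j}\log^+\Phi(\beta)\Big).
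\]
\end{lem}

\begin{proof}
Regard the members of the sets $Z_i$ and the points $\gamma_t$ as separately labelled points, carrying the radii $\rho$ and $\rho_t$, respectively. For two labelled points $y$ and $y'$, let $d^*(y,y')$ be the maximum of their distance and their two radii. They are both counted in the same ball of radius $r$ exactly when $d^*(y,y')\leq r$. For large $T$,
\[
\int_\rho^T\mathbf{1}_{d^*(y,y')\leq r}\,\frac{dr}r=\log T-\log d^*(y,y').
\]
We expand \eqref{eqn:pairing} using this identity. The terms $\log T$ cancel, leaving
\begin{align*}
Q(i,j)={}&-\sum_{\alpha\in Z_i,\,\beta\in Z_j}\log d^*(\alpha,\beta)-\frac{m^2}{N^2}\sum_{t,t'}\log d^*(\gamma_t,\gamma_{t'})\\
&+\frac mN\sum_t\Big(\sum_{\alpha\in Z_i}\log d^*(\alpha,\gamma_t)+\sum_{\beta\in Z_j}\log d^*(\beta,\gamma_t)\Big).
\end{align*}
By \eqref{eqn:radii}, we have $\sum_{t'}\log d^*(\gamma_t,\gamma_{t'})\geq-\log c$ for each $t$. It therefore suffices to show that
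\begin{equation}
\label{eqn:potential}
c\prod_td^*(\alpha,\gamma_t)\leq\max\{1,\Phi(\alpha)\}.
\end{equation}
If $d(\alpha,\gamma_t)>\rho_t$ for all $t$, then the left side equals $\Phi(\alpha)$. Otherwise, among the indices $t$ with $d(\alpha,\gamma_t)\leq\rho_t$, choose one, say $t_1$, for which $\rho_t$ is largest. The ultrametric inequality gives $d^*(\alpha,\gamma_t)\leq\max\{d(\gamma_{t_1},\gamma_t),\rho_{t_1}\}$ for every $t$. Now \eqref{eqn:potential} follows from \eqref{eqn:radii}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}

Discard from $\mathcal{A}$ the factors described in Lemma \ref{lem:liouville}. Among the rest, choose $R=n^{15}$ factors $A_1,\ldots,A_R$ of the same degree $m$. Let $Z_i$ be the set of roots of $A_i$, viewed in $\CC$ or $\overline{\Q}_p$ according to the context. These sets are pairwise disjoint. Put
\[
\theta=\frac mn,\qquad E=D\theta h\min\{1,\theta n^{7/10}\}.
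\]
Since $1/n\leq\theta\leq1$, we have
\begin{equation}
\label{eqn:E}
E\geq D\theta^2h\geq hn^{-2}\geq n^3.
\end{equation}
We also have
\begin{equation}
\label{eqn:ell}
\sum_{\alpha\in Z_i}\log^+|\alpha|\leq2h\min\{1,\theta n^{7/10}\}.
\end{equation}
Indeed, if $m>n^{3/10}$, then this follows from $\log M(A_i)\leq2h$. If $m\leq n^{3/10}$, then each term is at most $hn^{-3/10}$.

Let $q=p^e$ in Part 1 and $q=1$ in Part 2. We form a local pairing at infinity and at each prime dividing $a/q$.

\subsubsection*{The finite places}
Let $v$ be a prime dividing $a/q$. Write $F=x^DG+F_0$ with $\deg F_0<D$, so that $G\in\Z[x]$ has degree $n-D$ and leading coefficient $a$. We claim that $|G(\alpha)|_v\leq1$ for each $\alpha\in Z_i$. This is clear if $|\alpha|_v\leq1$. If $|\alpha|_v>1$, then it follows from the identity
\[
G(\alpha)=-\alpha^{-D}(F_0(\alpha)+u(\alpha)),
\]
which holds for some $u\in\cU$.

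Let $Q_v$ be the local pairing formed with $d(y,y')=|y-y'|_v$ and $c=|a|_v$, the points $\gamma_t$ being the roots of $G$. Then $\Phi=|G|_v$. Since each $a\gamma_t$ is an algebraic integer, \eqref{eqn:rho_lower} holds with $V=|a|_v^{-1}$. Lemma \ref{lem:local} now gives
\begin{equation}
\label{eqn:finite}
Q_v(i,j)\leq-\sum_{\alpha\in Z_i,\,\beta\in Z_j}\log|\alpha-\beta|_v-\frac{m^2}{n-D}\log|a|_v\qquad(i\neq j),
\end{equation}
as well as $Q_v(i,i)\ll n^3\log|a|_v^{-1}$.

If a prime $v$ does not divide $a/q$, then it does not divide the leading coefficient of any $A_i$. In that case, all the roots are $v$-adically integral, so
\begin{equation}
\label{eqn:good}
0\leq-\sum_{\alpha\in Z_i,\,\beta\in Z_j}\log|\alpha-\beta|_v\qquad(i\neq j).
\end{equation}

\subsubsection*{The archimedean place}
Let $Y\subset\CC$ consist of the roots of $F$ and of all the $A_i$, so that $|Y|\leq n^{17}$. For $y,y'\in Y$, let $d(y,y')$ be the least $r\geq0$ such that $y$ and $y'$ are joined by a chain in $Y$ with steps of length at most $r$. This is an ultrametric, and
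\begin{equation}
\label{eqn:compare}
d(y,y')\leq|y-y'|\leq|Y|\,d(y,y').
\end{equation}

Let $Q_\infty$ be the local pairing formed with this $d$ and $c=|a|$, the points $\gamma_t$ being the roots of $F$. We may take $V=2L(F)$ in \eqref{eqn:rho_lower}. For $\alpha\in Z_i$, we have
\[
\Phi(\alpha)\leq|F(\alpha)|\leq L_0\max\{1,|\alpha|\}^D.
\]
Replacing $d(\alpha,\beta)$ by $|\alpha-\beta|$ in Lemma \ref{lem:local} costs at most $m^2\log|Y|\ll n^3$. Thus, by \eqref{eqn:E} and \eqref{eqn:ell},
\begin{equation}
\label{eqn:arch}
Q_\infty(i,j)\leq-\sum_{\alpha\in Z_i,\,\beta\in Z_j}\log|\alpha-\beta|-\frac{m^2}n\log|a|+O(E)\qquad(i\neq j),
\end{equation}
and $Q_\infty(i,i)\ll n^3h$.

\subsubsection*{The global pairing}
The matrix $Q=Q_\infty+\sum_{v\mid a/q}Q_v$ is positive semidefinite. If $i\neq j$, then $\prod_{\alpha\in Z_i,\,\beta\in Z_j}(\alpha-\beta)$ is a nonzero rational number. We add \eqref{eqn:finite}, \eqref{eqn:good}, and \eqref{eqn:arch} and apply the product formula to find that
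\[
Q(i,j)\leq\frac{m^2}{n-D}\log\frac{|a|}q-\frac{m^2}n\log|a|+O(E)\leq2D\theta^2\log|a|-n\theta^2\log q+O(E).
\]
In view of \eqref{eqn:E}, we conclude that
\begin{equation}
\label{eqn:global}
Q(i,j)\leq-n\theta^2\log q+O(E)\quad(i\neq j),\qquad Q(i,i)\ll n^3h.
\end{equation}

\begin{proof}[Proof of Part 1]
The sum of all entries of $Q$ is nonnegative. By \eqref{eqn:E} and \eqref{eqn:global},
\[
n\theta^2\log q\ll E+n^3h/R\ll E\leq D\theta^2hn^{7/10}.
\]
Hence $\log q\ll Dhn^{-3/10}\leq hn^{-4/15}$.
\end{proof}

\begin{proof}[Proof of Part 2]
Label the isolated roots as $\gamma_1,\ldots,\gamma_s$, and let $r_1,\ldots,r_s$ be the associated radii. Let $x_i(t)=1$ if $Z_i$ meets the disc $|z-\gamma_t|\leq r_t$, and let $x_i(t)=0$ otherwise. Define $y_i\in\mathbb{R}^s$ by $y_i(t)=x_i(t)-\theta$.

For $t\leq s$, it follows from \eqref{eqn:radii} and \eqref{eqn:compare} that
\[
\rho_t\leq|Y|^n/|F'(\gamma_t)|\leq|Y|^nr_t.
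\]
Suppose that
\begin{equation}
\label{eqn:range}
|Y|^nr_t\leq r<e^{\Delta}r_t/|Y|,
\end{equation}
and let $\mathcal{B}$ be the $d$-ball of radius $r$ about $\gamma_t$. By \eqref{eqn:compare} and the definition of an isolated root, $\mathcal{B}$ consists exactly of the points of $Y$ in the disc $|z-\gamma_t|\leq r_t$. It contains just one root of $F$, so different $t$ give different balls, and $\sigma_i(\mathcal{B},r)=y_i(t)$.

The range \eqref{eqn:range} has measure $\Delta-(n+1)\log|Y|\geq\Delta/2$ with respect to $dr/r$. Every term in \eqref{eqn:pairing} is positive semidefinite. Therefore $Q-\Gamma$ is positive semidefinite, where
\[
\Gamma_{ij}=\frac\Delta2\langle y_i,y_j\rangle.
\]
Since $n^3hR^{-1/3}=hn^{-2}\leq E$, Lemma \ref{lem:schur} and \eqref{eqn:global} yield
\begin{equation}
\label{eqn:rms}
\Delta\Sigma\ll E,\qquad\text{where}\quad\Sigma=\Big(\frac1{R^2}\sum_{i,j}\langle y_i,y_j\rangle^2\Big)^{1/2}.
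\end{equation}

It remains to bound $\Sigma$ from below. Put $\pi_t=R^{-1}\sum_ix_i(t)$. The Cauchy--Schwarz inequality gives
\[
\Sigma\geq\frac1{R^2}\sum_{i,j}\langle y_i,y_j\rangle=\sum_{t\leq s}(\pi_t-\theta)^2.
\]
Since $\theta\leq1/2$, we have $y_i(t)^2\geq x_i(t)/4$. Keeping only the terms with $t=t'$, we obtain
\[
\Sigma^2=\sum_{t,t'\leq s}\Big(\frac1R\sum_iy_i(t)y_i(t')\Big)^2\geq\sum_{t\leq s}\frac{\pi_t^2}{16}.
\]
If $\pi_t\leq\theta/2$ for at least half of the indices $t$, then the first bound gives $\Sigma\gg s\theta^2$. Otherwise, the second gives $\Sigma\gg\theta\sqrt s\geq s\theta n^{-1/2}$. By \eqref{eqn:rms} and the definition of $E$, we have $s\Delta\ll Dhn^{7/10}$ in the first case and $s\Delta\ll Dhn^{1/2}$ in the second. Both bounds are $O(hn^{11/15})$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:critical}}

We begin with a criterion for producing isolated roots.

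\begin{lem}
\label{lem:koebe}
Let $F\in\Z[x]$ have degree $n$, let $0\leq j<n$, and put $\phi(z)=F(z)/z^j$. Let $\Omega\subset\CC$ be an open set, not containing $0$ if $j>0$, which $\phi$ maps properly onto the disc $|\zeta|<T$. Suppose that $\Omega$ contains $\nu$ zeros and $\kappa$ critical points of $\phi$, counted with multiplicity.
\begin{enumerate}
\item At least $\nu-2\kappa$ components of $\Omega$ are mapped conformally onto the disc.
\item Let $\Omega'$ be such a component, and let $0<\eta<T/32$. If $|u(z)/z^j|\leq\eta$ for all $z\in\Omega'$ and $u\in\cU$, then the root of $F$ in $\Omega'$ is $\Delta$-isolated with $\Delta=\log(T/(32\eta))$.
\end{enumerate}
\end{lem}

\begin{proof}
A component on which $\phi$ has degree $l$ contains $l$ zeros. By the Riemann--Hurwitz formula, it contains at least $l-1$ critical points. The components with $l\geq2$ therefore contain at most $2\kappa$ zeros in total, which proves Part 1.

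For Part 2, let $\psi$ be the inverse of $\phi$ on $\Omega'$, and let $\gamma=\psi(0)$. By Rouch\'e's theorem, the function $\zeta+u(\psi(\zeta))/\psi(\zeta)^j$ has exactly one zero in $|\zeta|<T/2$, and this zero satisfies $|\zeta|\leq\eta$. By Koebe's one-quarter theorem, the image of $|\zeta|<T/2$ under $\psi$ contains the disc $|z-\gamma|<T|\psi'(0)|/8$. By Koebe's growth theorem, $|\psi(\zeta)-\gamma|\leq4|\zeta\psi'(0)|$ for $|\zeta|\leq T/2$.

We may therefore take $r=4\eta|\psi'(0)|$, provided that $r\geq1/|F'(\gamma)|$. This holds because $\psi'(0)=\gamma^j/F'(\gamma)$, while the hypothesis with $u=1$ gives $\eta|\gamma^j|\geq1$.
\end{proof}

Write $f=\sum_{i=0}^na_ix^i$, with $a_n=a$, and put $h=\log L(f)$. By Proposition \ref{prop:small}, we may assume that $h>n^5$. In each case below, we choose a polynomial $F$ of degree $n$ with leading coefficient $a$ and $L(F-f)\leq3$, so that \eqref{eqn:h} holds. We then derive a contradiction from the assumption
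\begin{equation}
\label{eqn:assume}
\text{$F+u$ is reducible over $\Q$ for every $u\in\cU$.}
\end{equation}
This will show that $\dd(f)\leq L_0+3$.

Under \eqref{eqn:assume}, each of the $n^{17}$ polynomials supplied by Lemma \ref{lem:admissible}(2) has an irreducible factor of degree between $1$ and $n/2$, and these factors are distinct. By Proposition \ref{prop:large}(2), if $F$ has $s$ roots which are $\Delta$-isolated and $\Delta\geq n^2$, then
\begin{equation}
\label{eqn:target}
s\Delta\ll hn^{11/15}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\log|a|\geq h/2$, and write $P(a)=p^e$. Choose $F\in\{f,f+x^{n-1}\}$ so that $p$ does not divide the coefficient of $x^{n-1}$. Then every $F+u$ has degree exactly $n-1$ modulo $p$. If $F+u$ is a product of two nonconstant polynomials in $\Z[x]$, then $p$ cannot divide both leading coefficients.

Under \eqref{eqn:assume}, each polynomial from Lemma \ref{lem:admissible}(2) thus has a nonconstant irreducible factor whose leading coefficient is prime to $p$. Proposition \ref{prop:large}(1) gives $\log P(a)\ll hn^{-4/15}$. But \eqref{eqn:hyp} gives $\log P(a)\geq hn^{-1/4}/2$, which is a contradiction for large $n$.

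Now suppose that $\log|a|<h/2$. We look for a large circle on which one term of $f$ dominates. The function
\[
\Psi(\lambda)=\max_{i\colon a_i\neq0}\big(\log|a_i|-(n-i)\lambda\big)
\]
is piecewise linear. Its slope is $-\nu(\lambda)$, where $\nu(\lambda)=n-i$ and $i$ attains the maximum. We have $\Psi(0)\geq h-\log(n+1)$, $\Psi(h)=\log|a|$, and $0\leq\nu(\lambda)\leq n$. Hence
\[
\int_{h/(10n)}^h\nu(\lambda)\,d\lambda\geq\frac h3.
\]
The set of $\lambda$ at which two of the linear functions defining $\Psi$ differ by less than $3\log n$ has measure $O(n^2\log n)$. It contributes $O(n^3\log n)=o(h)$ to the integral. There is therefore a point $\lambda\in[h/(10n),h]$ outside this set at which $\nu=\nu(\lambda)$ satisfies
\begin{equation}
\label{eqn:scale}
\lambda\nu\geq\frac h{4\log(10n)}.
\end{equation}

Put $i=n-\nu$, so that $i<n$, and choose $j\in\{n-2,n-1\}$ with $j\neq i$. On the circle $|z|=e^\lambda$, the term $a_iz^i$ is at least $n^3$ times as large as every other term of $f$. In particular, $|f(z)|\geq|z|^n$ there. By Rouch\'e's theorem, each of the polynomials
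\[
xf'-jf\qquad\text{and}\qquad f+tx^j\quad(t=0,1,2,3)
\]
has exactly $i$ roots inside the circle and $\nu$ roots outside it.

Thus $f(z)/z^j$ has $\nu$ critical points outside the circle. The four discs $|\zeta+t|<1/2$ are disjoint, so we may choose $t\in\{0,1,2,3\}$ such that at most $\nu/4$ of these critical points are mapped into the corresponding disc. Let
\[
F=f+tx^j,\qquad\Omega=\{z\colon|z|>e^\lambda,~|F(z)/z^j|<1/2\}.
\]
The function $|F(z)/z^j|$ exceeds $1$ on the circle and tends to infinity with $|z|$. Hence Lemma \ref{lem:koebe} applies with $T=1/2$, $\kappa\leq\nu/4$, and $\eta=L_0e^{(D-j)\lambda}$. We obtain $s\geq\nu/2$ roots which are $\Delta$-isolated, where
\[
\Delta=(j-D)\lambda-\log(64L_0)\geq n\lambda/2\geq n^2.
\]
By \eqref{eqn:scale}, we have $s\Delta\gg hn/\log n$. This contradicts \eqref{eqn:target}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
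We apply Lemma \ref{lem:koebe} with
\[
F=f,\qquad j=0,\qquad T=\exp(hn^{-1/4}),\qquad\Omega=\{z\colon|f(z)|<T\}.
\]
By hypothesis, $\kappa\leq n/3$, so at least $n/3$ components of $\Omega$ are mapped conformally. Since $\log M(f)\leq h$, at most $n/6$ roots of $f$ have modulus greater than $e^{6h/n}$. Every point of $\Omega$ lies within $T^{1/n}$ of a root of $f$, so each component has diameter at most $2nT^{1/n}$.

It follows that at least $n/6$ of the conformally mapped components lie in the disc $|z|\leq e^{7h/n}$. On these, we may take $\eta=L_0e^{7Dh/n}$. We obtain $s\geq n/6$ roots which are $\Delta$-isolated, where
\[
\Delta=hn^{-1/4}-7Dh/n-\log(32L_0)\geq hn^{-1/4}/2\geq n^2.
\]
Then $s\Delta\gg hn^{3/4}$, which contradicts \eqref{eqn:target} because $3/4>11/15$.
\end{proof}

\end{document}
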